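\documentclass[leqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs}
\usepackage[margin=28truemm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\D}{\mathscr{D}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\hl}{\hat{\lambda}}
\newcommand{\Td}{\operatorname{Td}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\Sym}{\operatorname{Sym}}

\begin{document}

\title[A Kronecker limit formula for IHS manifolds]{Analytic torsion for irreducible holomorphic symplectic manifolds: a Kronecker limit formula in every dimension}
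\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Quillen metrics for the Ricci-flat metrics of irreducible holomorphic symplectic manifolds of any dimension and any deformation type with $b_2\geq 7$. No automorphism is needed. For a tensor bundle twisted by a line bundle, we compute the dependence of the Quillen metric on the K\"ahler class and its curvature on the polarized moduli space. Both are absolutely convergent series of elementary functions of the periods, indexed by the wall classes. For acyclic twists of negative square, this expresses the Ray--Singer torsion itself as an infinite product. We determine all coefficients for line bundles on manifolds of $K3^{[2]}$-type.
\end{abstract}

\maketitle

\setcounter{section}{-1}

\section{Introduction}

Ray and Singer \cite{RS} used Kronecker's limit formula to write the analytic torsion of a flat line bundle on an elliptic curve as an infinite product. This paper gives a formula of the same kind for irreducible holomorphic symplectic manifolds with their Ricci-flat metrics.

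Most of what is known about torsion on Ricci-flat manifolds concerns special combinations of torsions. The combination of Bershadsky--Cecotti--Ooguri--Vafa \cite{BCOV} leads to the BCOV invariant of Fang--Lu--Yoshikawa \cite{FLY} and Eriksson--Freixas i Montplet--Mourougane \cite{EFM}. For hyperk\"ahler manifolds this invariant is constant in families \cite{EFM}, and the torsion of every hyperholomorphic bundle is trivial \cite{GK}, \cite{LY}. Non-trivial invariants appear when there is an antisymplectic involution. They were constructed for K3 surfaces by Yoshikawa \cite{Y} and for manifolds of $K3^{[2]}$-type by Imaike \cite{I1}. For certain natural involutions, Imaike \cite{I3} identified the latter invariant, up to a constant, with the BCOV invariant of a Calabi--Yau fourfold, and in some cases with the norm of a Borcherds product.

These invariants are arranged so that the K\"ahler class drops out. The torsion of a single bundle twisted by a line bundle has no such property. The formulas of Bismut--Gillet--Soul\'e \cite{BGS} express its variation through the curvature tensor of the Ricci-flat metric and through harmonic forms, neither of which is known explicitly. We show that the resulting integrals can nevertheless be evaluated in terms of periods. To our knowledge, no such evaluation has been published.

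\medskip

Fix a deformation type of irreducible holomorphic symplectic manifolds of dimension $2n$ with $b_2\geq7$. All known types satisfy this condition. Let $\Lambda$ be the second cohomology lattice with its Beauville--Bogomolov--Fujiki form $(\,,\,)$. Put $V=\Lambda_\R$, $q(x)=(x,x)$ and $|x|=|q(x)|^{1/2}$. K\"ahler classes are always normalized by $q(\omega)=1$.

Let $X$ be a marked manifold of this type and let $L$ be a line bundle on $X$. We write $a=c_1(L)$ and $\kappa=q(a)$. Let $E$ be a tensor bundle of degree $d$, that is, the bundle associated with $TX$ by a holomorphic representation of $GL_{2n}(\C)$ in which a scalar $z$ acts as $z^d$. For example, $\Omega^p_X$ has degree $-p$. Given a K\"ahler class $\omega$, we equip $X$ with the Ricci-flat metric and $L$ with a metric whose curvature is harmonic. The latter is unique up to a constant. To remove this constant, we correct the determinant of the cohomology of $E\otimes L$ by powers of the determinants of the cohomology of the $L^k$ (\S\ref{ss-line}). The result is a line $\hl(E,L)$ with a Quillen metric $\|\cdot\|_\omega$ that depends only on $\omega$. If $E\otimes L$ is acyclic, then $\hl(E,L)=\C$ and $\|1\|^2_\omega$ is the Ray--Singer torsion $\tau(E\otimes L,\omega)$.

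Let $\D\subset\Lambda$ be the set of primitive wall classes (MBM classes). Each $\delta\in\D$ carries a polynomial $w_\delta(y,\kappa)$, odd in $y$, defined as follows. Let $X_+$ and $X_-$ have the same period and K\"ahler cones with a common face in $\delta^\perp$, where $\pm\delta$ is positive on the cone of $X_\pm$. Deform both over a disc which is transversal to $\delta^\perp$ and on which $a$ stays of type $(1,1)$. The two families agree away from the centre. The resulting identification $\hl_-\to\hl_+$ vanishes at the centre to order $w_\delta((\delta,a),\kappa)$ (Proposition \ref{p-wall}). Thus $w_\delta$ is a Riemann--Roch number of a flop. For fixed $E$, only finitely many polynomials occur.

Let $P\subset V$ be the positive three-plane spanned by $\omega$ and the real and imaginary parts of the symplectic form. We write $x=x_++x_-$ according to $V=P\oplus P^\perp$. For $e\in P^\perp$ with $q(e)=-1$, put
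\[
\D(P,e)=\{\delta\in\D\,;\ (\delta,e)>|\delta_+|\}.
\]
For $\delta\in\D(P,e)$, define $\mu_\delta,\rho_\delta>0$ by
\[
\mu_\delta\cosh\rho_\delta=(\delta,e),\qquad \mu_\delta\sinh\rho_\delta=|\delta_+|.
\]
Define polynomials $U_j(t)$ by $U_0=1$, $U_1=2t$, $U_{j+1}=2tU_j+\kappa U_{j-1}$, and expand
\[
w_\delta(\mu_\delta t,\kappa)=\sum_{j=1,3,\dots,2n+1}c_{\delta,j}\,U_j(t).
\]
Our series is
\begin{equation}\label{e-series}
\mathcal S_\kappa(P,e;t)=\sum_{\delta\in\D(P,e)}\sum_j c_{\delta,j}\,U_j(t)\,G_j(\rho_\delta),
\qquad G_j(\rho)=\frac{\exp(-(j+1)\rho)}{\sinh\rho}.
\end{equation}

\begin{thm}\label{t-1}
The series \eqref{e-series} converges absolutely. There is a unique polynomial $\Psi_\kappa(P;\cdot)$ on $P^\perp$ such that $\Psi_\kappa(P;0)=0$ and
\[
\frac{\partial}{\partial t}\Psi_\kappa(P;te)=-\mathcal S_\kappa(P,e;t)
\]
for all $e$ and $t$. For every $X$, $L$ and $\omega$, the derivative of $\log\|\cdot\|^2_\omega$ with respect to $\omega$ in a direction $v\in P^\perp$ equals
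\[
\frac{d}{d\epsilon}\Big|_{\epsilon=0}\Psi_\kappa(P;a_-+\epsilon v).
\]
\end{thm}

In the acyclic case we obtain the torsion itself, with no undetermined constant.

\begin{thm}\label{t-2}
Suppose that $E\otimes L$ is acyclic and $\kappa<0$. Put $e_0=a/|a|$, let $\omega_0$ be a K\"ahler class orthogonal to $a$, and let $P_0$ be its three-plane. Put
\[
\omega_s=\cosh s\ \omega_0+\sinh s\ e_0,\qquad e_s=\sinh s\ \omega_0+\cosh s\ e_0 .
\]
If $\omega_s$ is a K\"ahler class, then
\[
\tau(E\otimes L,\omega_s)=\prod_{\delta\in\D(P_0,e_0)}\exp\Big(-\sum_j c_{\delta,j}\,|a|^j\int_0^s\frac{\sinh((j+1)r)}{\sinh r}\,G_j(\rho_\delta(r))\,dr\Big),
\]
where $\mu_\delta\cosh\rho_\delta(r)=(\delta,e_r)$. The product converges absolutely.
\end{thm}

If no wall class is of type $(1,1)$ on $X$, every K\"ahler class is of the form $\omega_s$. Acyclic examples exist in every dimension $2n$ (\S\ref{ss-k32}).

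The same series governs the dependence on the complex structure.

\begin{thm}\label{t-3}
Let $L$ be ample and $\omega=a/|a|$, and let $\pi:\X\to\operatorname{Def}(X,L)$ be the Kuranishi family. There is a quadratic form $H$ on $P^\perp$ whose value at each $e$ with $|e|=1$ is
\[
H(e)=-\sum_{\delta\in\D(P,e)}\sum_j(j+1)\,\kappa^{(j-1)/2}\,c_{\delta,j}\,G_j(\rho_\delta).
\]
Consider a complex tangent line of $\operatorname{Def}(X,L)$ along which the period moves in the direction $v'+iv''$, where $v',v''\in P^\perp$. On this line,
\[
c_1\big(\hl(E,L),\|\cdot\|_\omega\big)
=\Big(\frac{|a|}{2}\cdot\frac{H(v')+H(v'')}{|v'|^2+|v''|^2}-\frac{n+d}{2}\,\chi(E\otimes L)\Big)\,c_1\big(\pi_*\Omega^2_\pi,h_{L^2}\big).
\]
\end{thm}

When $E\otimes L$ has cohomology, these are statements about the Quillen metric. We do not compute the torsion and the $L^2$-metric separately in that case.

\medskip

The proof rests on hyperk\"ahler rotation. A subspace $W\subset V$ of signature $(3,1)$ defines a hyperbolic three-space of hyperk\"ahler metrics. Each geodesic in it is a variation of the K\"ahler class for some complex structure. We show that the derivative of the Quillen metric satisfies a Bogomolny equation on this space, so that its components are eigenfunctions of the Laplacian. Their singularities are simple poles at the walls. We deduce this from birational geometry, without any estimate for degenerating Ricci-flat metrics. If $W$ is rational and anisotropic, the maximum principle on a compact quotient identifies the eigenfunctions with sums of Green functions. Such $W$ are dense because $b_2\geq7$.

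Several ideas have precedents. Monopoles on hyperbolic space and their scattering along geodesics go back to Atiyah \cite{At}. In string theory on K3 surfaces, Kiritsis--Obers--Pioline \cite{KOP} and Lin--Shao--Wang--Yin \cite{LSWY} found that a certain four-point coupling is automorphic, and the latter derived a second order differential equation for it from supersymmetry. That the series \eqref{e-series} produces a polynomial on $P^\perp$ is an analogue of Zagier's theorem \cite{Za} on sums of positive parts of quadratic polynomials.

Section \ref{s-1} collects the facts we quote and defines $\hl(E,L)$. Section \ref{s-2} contains the proofs of the three theorems. Section \ref{s-3} treats the BCOV combination twisted by a line bundle, and computes the polynomials $w_\delta$ for line bundles on manifolds of $K3^{[2]}$-type.

\section{Preliminaries}\label{s-1}

\subsection{Analytic torsion and Quillen metrics}

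Let $(\mathcal E,h)$ be a holomorphic Hermitian bundle on a compact K\"ahler manifold $(X,h_T)$. Let $\zeta_p$ be the spectral zeta function of the Dolbeault Laplacian on $\mathcal E$-valued $(0,p)$-forms. We put
\[
\tau(\mathcal E)=\exp\Big(-\sum_p(-1)^pp\,\zeta_p'(0)\Big),\qquad
\lambda(\mathcal E)=\bigotimes_p\big(\det H^p(X,\mathcal E)\big)^{(-1)^p}.
\]
The Quillen metric on $\lambda(\mathcal E)$ is $\|\cdot\|_Q^2=\tau(\mathcal E)\|\cdot\|^2_{L^2}$. We use the following results of \cite{BGS}.

\begin{itemize}
\item[(Q1)] For a path of K\"ahler metrics $h_T$ and Hermitian metrics $h$, with curvatures $R_T$ and $R_{\mathcal E}$,
\[
\frac{d}{ds}\log\|\cdot\|_Q^2=\frac{d}{d\epsilon}\Big|_{\epsilon=0}\int_X\Td\Big(\frac{i}{2\pi}R_T+\epsilon h_T^{-1}\dot h_T\Big)\ch\Big(\frac{i}{2\pi}R_{\mathcal E}+\epsilon h^{-1}\dot h\Big).
\]
\item[(Q2)] For a proper holomorphic submersion with smoothly varying metrics, the Quillen metric on the Knudsen--Mumford determinant is smooth \cite[III, \S3]{BGS}. The total space need not be K\"ahler.
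\item[(Q3)] Suppose that the K\"ahler forms of the fibres are restrictions of a closed real $(1,1)$-form. Then $c_1(\lambda(\mathcal E),\|\cdot\|_Q)$ is the two-form part of the fibre integral of the Chern--Weil form $\Td\cdot\ch$. Along a lift $\tilde\xi$ which is orthogonal to the fibres for the closed form, the Chern connection of the relative tangent bundle is $\Lie_{\tilde\xi}+\frac12g^{-1}\Lie_{\tilde\xi}g$ \cite[II, Theorem 1.7]{BGS}. Here $g$ is the metric of the fibres and $\Lie$ is the Lie derivative.
\end{itemize}

\subsection{Periods and walls}

Fix a connected component $\mathfrak M$ of the moduli space of marked manifolds of the given type. Let $\Gamma\subset O(\Lambda)$ be its stabilizer, the monodromy group. We use the following facts.

\begin{itemize}
\item[(T1)] The period map of $\mathfrak M$ is a surjective local isomorphism. Fix a period, and remove from the positive cone of $H^{1,1}$ the hyperplanes $\delta^\perp$ with $\delta\in\D\cap H^{1,1}$. Taking K\"ahler cones gives a bijection between the points of $\mathfrak M$ with this period and the remaining chambers \cite{V}, \cite[Theorem 5.16]{Ma1}, \cite{AV1}.
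\item[(T2)] The group $\Gamma$ has finite index in $O(\Lambda)$ \cite{V}, \cite{BL}. The set $\D=-\D$ consists of vectors of negative square, and it is a finite union of $\Gamma$-orbits \cite{AV3}.
\item[(T3)] There is a universal family over $\mathfrak M$ \cite{Ma2}.
\end{itemize}

Let $\G$ be the space of positive three-planes in $V$. The choice of $\mathfrak M$ orients these planes. The wall of $\delta\in\D$ is the submanifold $\{P\perp\delta\}$, which has codimension three. By (T2) the walls are locally finite. Let $\G^\circ$ be their complement.

Let $\omega_1,\omega_2,\omega_3$ be an oriented orthonormal basis of $P\in\G^\circ$. By (T1), exactly one point of $\mathfrak M$ has period $\omega_2+i\omega_3$ and admits $\omega_1$ as a K\"ahler class. Its Ricci-flat metric $g$ is hyperk\"ahler, with complex structures $I_1,I_2,I_3=I_1I_2$ and K\"ahler forms $g(I_k\cdot,\cdot)$ in the classes $\omega_k$. The marked Riemannian manifold $M=M_P$ does not depend on the basis; see \cite[\S4]{AV2}. Over a small ball $B\subset\G^\circ$ these manifolds form a smooth family $\pi:\mathcal M\to B$.

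\subsection{The line $\hl(E,L)$}\label{ss-line}

Put $N=2n+1$. Let $r_0,\dots,r_N$ be the rational numbers such that $\sum_kr_kp(k)=p'(0)$ for all polynomials $p$ of degree at most $N$. Using formal rational powers, we define
\[
\ell(L)=\bigotimes_{k=0}^N\lambda(L^k)^{r_k},\qquad
\hl(E,L)=\lambda(E\otimes L)\otimes\ell(L)^{-\chi(E\otimes L)/(n+1)}.
\]
Scalar automorphisms of $L$ act on $\ell(L)$ with weight $\sum_kr_kk\chi(L^k)=\chi(\mathcal O_X)=n+1$. Hence they act trivially on $\hl(E,L)$, and the Quillen metric $\|\cdot\|_\omega$ does not change when the metric of $L$ is rescaled.

We define two invariant polynomials of degree $N$ on $\R\oplus\mathfrak{sp}(n)$:
\[
\Xi_E(x,R)=\Big[\exp(x)\Td\Big(\frac{iR}{2\pi}\Big)\ch_E\Big(\frac{iR}{2\pi}\Big)\Big]_N,\qquad
\Xi_0(x,R)=x\Td_{2n}\Big(\frac{iR}{2\pi}\Big).
\]
The first belongs to $\lambda(E\otimes L)$. The second equals $\sum_kr_k\Xi_{\mathcal O}(kx,R)$ and belongs to $\ell(L)$. Both are odd in $x$, because invariant polynomials on $\mathfrak{sp}(n)$ are even. The letter $\Xi$ denotes either of them, and also its symmetric $N$-linear form.

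\section{Comparison between the Quillen metric and the series over walls}\label{s-2}

\subsection{Variation of the K\"ahler class}

Let $P\in\G^\circ$. We write $\alpha(a)$ for the harmonic form on $M$ in a class $a\in V$. Let $\mathfrak{sp}$ be the bundle of skew endomorphisms of $TM$ that commute with all $I_k$. The curvature $R$ takes values in $\mathfrak{sp}$. For $v\in P^\perp$ we have $\alpha(v)=g(A_v\cdot,\cdot)$ with a section $A_v$ of $\mathfrak{sp}$.

A unit quaternion $J$ acts on forms by $J^*\beta=\beta(J\cdot,\dots,J\cdot)$. On bundle-valued forms we let it act on the form part only. This action fixes $R$, the forms $\alpha(v)$ with $v\in P^\perp$, and all forms of top degree. It rotates $\alpha(P)$, and an imaginary $J$ acts there as the half turn about its own axis. For imaginary $J$ and a function or section $\Phi$, put $d_J^c\Phi=-(\nabla\Phi)\circ J$. We abbreviate $d^c_{I_k}$ to $d^c_k$, so that $dd_k^c=2i\partial\bar\partial$ for $I_k$. Laplacians are $\Delta=\operatorname{div}\grad$.

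For $v\in P^\perp$ and $a\in V$, let $f_{v,a}$ be a solution of
\[
\Delta f_{v,a}=\langle\alpha(v),\alpha(a)\rangle+\text{const}.
\]
Put
\[
F(a)=(\alpha(a),R),\qquad \Phi_v(a)=\big(f_{v,a},\tfrac12A_v\big).
\]
These are a two-form and a section with values in $\R\oplus\mathfrak{sp}$. We fix the additive constant in $f_{v,a}$ by
\begin{equation}\label{e-norm}
\int_M\Xi_0\big(\Phi_v(a),F(a)^{N-1}\big)=0 .
\end{equation}
This is possible because $\int_M\Td=n+1$. The function $f_{v,a}$ is then bilinear in $v$ and $a$. It vanishes for $a\in P$. Indeed, it is constant in that case, and the term of \eqref{e-norm} that contains $\alpha(a)$ changes sign under a suitable $J^*$. We define
\begin{equation}\label{e-phi}
\phi(P,v;a)=-4\pi N\int_M\Xi_E\big(\Phi_v(a),F(a)^{N-1}\big).
\end{equation}
This function is smooth and $\Gamma$-invariant. It is linear in $v$ and an odd polynomial in $a$.

\begin{lem}\label{l-var}
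Keep the complex structure $I_k$ fixed and move the K\"ahler class $\omega_k$ with velocity $v\in P^\perp$.
\begin{enumerate}
\item The derivative of the K\"ahler form is $\alpha(v)$, and $g^{-1}\dot g=-I_kA_v$. For constant $a\in V$, the derivative of $\alpha(a)$ is $dd_k^cf_{v,a}$.
\item If $a=c_1(L)$ for a line bundle $L$ on $(M,I_k)$, the derivative of $\log\|\cdot\|^2_{\omega_k}$ is $\phi(P,v;a)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The volume form is constant along the path. So the derivative of the K\"ahler form is a closed primitive $(1,1)$-form in the class $v$, and hence equals $\alpha(v)$. This gives the formula for $\dot g$.

If $a$ has type $(2,0)+(0,2)$, then $\alpha(a)$ is constant and $f_{v,a}=0$. If $a$ has type $(1,1)$, the derivative of $\alpha(a)$ is $dd^c_kf$ for some $f$. The trace of $\alpha(a)$ is constant on $M$ at all times. Differentiating this condition shows that $\Delta f-\langle\alpha(v),\alpha(a)\rangle$ is constant.

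(2) By (1) we may choose the metrics of $L$ with $h^{-1}\dot h=-4\pi f_{v,a}$. Moreover $h_T^{-1}\dot h_T=-iA_v$. So the integrand in (Q1) is $\Xi$ evaluated at $F(a)-4\pi\epsilon\,\Phi_v(a)$. The factor $\lambda(E\otimes L)$ contributes \eqref{e-phi}, and $\ell(L)$ contributes zero by \eqref{e-norm}.
\end{proof}

By the action of the quaternions, $\phi$ is invariant under rotations of $a_+$. We can therefore write
\[
\phi(P,v;a)=\psi_{q(a)}(P,v;a_-),
\]
where $\psi_\kappa(P,v;b)$ is a polynomial in $\kappa\in\R$ and $b\in P^\perp$, odd in $b$.

\begin{lem}\label{l-Psi}
There is a unique polynomial $\Psi_\kappa(P;\cdot)$ on $P^\perp$ which vanishes at $0$ and whose derivative at $b$ in the direction $v$ is $\psi_\kappa(P,v;b)$.
\end{lem}

\begin{proof}
Let $a=x\omega_1+b$ with $x\neq0$ and $b\in P^\perp$. Suppose first that $a\in\Lambda$. By Lemma \ref{l-var}, $v\mapsto\phi(P,v;a)$ is a closed one-form on the space of normalized K\"ahler classes of $(M,I_1)$. The tangent space of this hyperboloid is $P^\perp$, and the covariant derivative of $a_-$ in a direction $v'$ is $-xv'$. Hence
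\[
(\nabla_{v'}\psi_\kappa)(P,v;b)-x\,\frac{d}{d\epsilon}\Big|_{\epsilon=0}\psi_\kappa(P,v;b+\epsilon v')
\]
is symmetric in $v$ and $v'$.

Applied to the multiples of $a$, this is a polynomial identity in the multiplier. So it holds for rational $a$. By continuity, with $P$ fixed and $\omega_1=\pm a_+/|a_+|$, it holds for real $a$. Replacing $x$ by $-x$ changes neither $\kappa$ nor $b$. Thus the second term is symmetric by itself whenever $\kappa>q(b)$, and therefore always. This says that $\psi_\kappa$ is a closed polynomial one-form on $P^\perp$.
\end{proof}

From now on $\Psi_\kappa$ denotes the polynomial of Lemma \ref{l-Psi}. Theorem \ref{t-1} is reduced to the following statement, which is proved in \S\ref{ss-proof}.

\begin{thm}\label{t-main}
For $P\in\G^\circ$, $e\in P^\perp$ with $q(e)=-1$, and $\kappa\in\R$, the series \eqref{e-series} converges absolutely and
\[
\psi_\kappa(P,e;te)=-\mathcal S_\kappa(P,e;t).
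\]
\end{thm}

\subsection{The Bogomolny equation}

We have $T_P\G=\operatorname{Hom}(P,P^\perp)$. Let $\partial_{k,v}$ be the tangent vector that sends $\omega_k$ to $v$ and the other two basis vectors to $0$.

A lift $\tilde\xi$ to $\mathcal M$ of a tangent vector $\xi$ of $B$ is called \emph{horizontal} if the Lie derivatives of the three K\"ahler forms along $\tilde\xi$ are harmonic on the fibre. Two horizontal lifts differ by a vector field along which these Lie derivatives are exact and harmonic, hence zero. Such a field is Killing, so it vanishes. By the local Torelli theorem and Lemma \ref{l-var}, each $\partial_{k,v}$ has a horizontal lift, namely the one that keeps $I_k$ fixed. These vectors span $T_P\G$. So every $\xi$ has a unique horizontal lift. We write $\Lie_\xi$ for $\Lie_{\tilde\xi}$, and put $K_\xi=g^{-1}\Lie_\xi g$.

Extend the Levi-Civita connections of the fibres to a connection $\nabla$ on the vertical tangent bundle by
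\[
\nabla_\xi=\Lie_\xi+\tfrac12K_\xi .
\]
This connection is metric. Along the path of Lemma \ref{l-var}, $K=-I_kA_v$ commutes with $I_k$ and anticommutes with $I_l$ for $l\neq k$, while $\Lie I_k=0$ and $\Lie I_l=-KI_l$. So all $I_l$ are parallel along this path, and $\nabla$ is an $Sp(n)Sp(1)$-connection. We write its curvature as $\bR+\bR'$, where $\bR$ takes values in $\mathfrak{sp}$ and $\bR'$ in the span of the $I_l$.

Let $T$ be the vertical part of $[\tilde\xi,\tilde\xi']$. On vertical fields, $\Lie_T-\nabla_T=-\nabla T$. Also
\[
\Lie_\xi K_{\xi'}-\Lie_{\xi'}K_\xi-K_{[\xi,\xi']}=g^{-1}\Lie_Tg-[K_\xi,K_{\xi'}].
\]
Together these give
\begin{equation}\label{e-hh}
(\bR+\bR')(\tilde\xi,\tilde\xi')=-(\nabla T)^{\mathrm{skew}}-\tfrac14[K_\xi,K_{\xi'}].
\end{equation}

For $a\in V$ there is a closed two-form $\Theta(a)$ on $\mathcal M$ such that
\begin{equation}\label{e-Theta}
\Theta(a)|_M=\alpha(a),\qquad \big(\iota_{\tilde\partial_{k,v}}\Theta(a)\big)|_M=d_k^cf_{v,a},\qquad \pi_*\Xi_0(\Theta(a),\bR)=0 .
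\end{equation}
To construct it, take a closed form in the class $a$ and add an exact form to obtain the first condition. By Lemma \ref{l-var}, the two sides of the second condition then have the same differential on $M$. Since $b_1(M)=0$, they agree after we add the differential of a one-form that vanishes on vertical vectors. Finally, we add the pullback of a closed form on $B$ to obtain the third condition. Put
\[
\bF(a)=(\Theta(a),\bR),\qquad \Omega_a=\pi_*\Xi_E(\bF(a)).
\]
Then $\Omega_a$ is a closed two-form on $B$.

Let $W\subset V$ have signature $(3,1)$, and let $\HH$ be one sheet of $\{e\in W;\ q(e)=-1\}$ with its hyperbolic metric. We embed $\HH$ in $\G$ by $e\mapsto P_e=W\cap e^\perp$, and call it a \emph{slice}. We only consider slices that meet $\G^\circ$. The tangent space $T_e\HH$ is $P_e$, and the embedding sends $\omega_k$ to $\partial_k:=\partial_{k,e}$. Over a slice we write $\Phi(a)$ for $\Phi_e(a)$ and $\phi(a)$ for $\phi(P_e,e;a)$, where $e$ is the moving point.

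In the next two statements we work at one point $P$. We put $a^\theta=a_--a_+$, and treat $a^\theta$ as a constant class when we differentiate.

\begin{lem}\label{l-point}
\begin{enumerate}
\item On the fibres, $\iota_{\tilde\partial_{k,v}}\bF(a)=d^c_k\Phi_v(a)$ and $\iota_{\tilde\partial_{k,v}}\bR'=0$.
\item Over a slice, $\bR'(\tilde\partial_2,\tilde\partial_3)=\frac12I_1$, and there is a constant $c$ with
\[
\bF(a)(\tilde\partial_2,\tilde\partial_3)=-\nabla_{\partial_1}\Phi(a^\theta)+(c,0).
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) For $\Theta(a)$ this is \eqref{e-Theta}. With $I_k$ fixed, the variation of the Chern connection of $TM$ is $\dot\nabla_Y=\frac12(\nabla_YK-I_k\nabla_{I_kY}K)$, where $K=-I_kA_v$. Hence
\[
(\bR+\bR')(\tilde\partial_{k,v},Y)=\dot\nabla_Y-\tfrac12\nabla_YK=-\tfrac12\nabla_{I_kY}A_v .
\]

(2) Choose the frame $\omega_k$ of $T\HH$ with vanishing covariant derivative at the given point. There $[\partial_k,\partial_l]=0$. Write $A=A_e$, $f=f_{e,e}$ and $f_a=f_{e,a}$. For the constant class $a$ that equals $\omega_l$ at the given point, we have $a_-=-(a,e)e$ along the slice. Thus, at the given point,
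\begin{equation}\label{e-fa}
f_{a}=0,\qquad \partial_lf_{a}=-f,\qquad \partial_kf_a=0\quad(k\neq l).
\end{equation}

We first compute $T=[\tilde\partial_2,\tilde\partial_3]$. By Lemma \ref{l-var},
\[
\Lie_T\alpha(a)=\Lie_{\partial_2}dd_3^cf_a-\Lie_{\partial_3}dd_2^cf_a .
\]
By \eqref{e-fa}, $\Lie_T\alpha(\omega_2)=-dd_3^cf$ and $\Lie_T\alpha(\omega_3)=dd_2^cf$. The vector field dual to $d_k^cf$ is $I_k\grad f$, so $I_1\grad f$ satisfies the same two equations. A vector field that preserves the holomorphic symplectic form is holomorphic, hence zero. Therefore
\[
T=I_1\grad f,\qquad dd_1^cf=2g\big((\nabla T)^{\mathrm{skew}}\cdot,\cdot\big).
\]

Next we treat $\bR$. Since $e$ moves with velocity $\omega_1$ along $\partial_1$, we have $\Lie_{\partial_1}\alpha(e)=dd_1^cf+\alpha(\omega_1)$. Differentiating $\alpha(e)=g(A\cdot,\cdot)$, and noting that $K_{\partial_1}=-I_1A$ commutes with $A$, we find
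\[
\nabla_{\partial_1}A=I_1A^2+2(\nabla T)^{\mathrm{skew}}+I_1 .
\]
As $[K_{\partial_2},K_{\partial_3}]=2I_1A^2$, formula \eqref{e-hh} becomes
\[
(\bR+\bR')(\tilde\partial_2,\tilde\partial_3)=-\tfrac12\nabla_{\partial_1}A+\tfrac12I_1 .
\]
This proves the assertions on $\bR$ and $\bR'$.

It remains to treat $\beta_1=\Theta(a)(\tilde\partial_2,\tilde\partial_3)$. Since $\Theta(a)$ is closed, Cartan's formula gives, on the fibre,
\begin{equation}\label{e-beta}
d\beta_1=\iota_T\alpha(a)-\Lie_{\partial_2}d_3^cf_a+\Lie_{\partial_3}d_2^cf_a .
\end{equation}
The right side is linear in $a$. By \eqref{e-fa} it equals $-df$ for $a=\omega_1$, and $0$ for $a=\omega_2,\omega_3$. This is the assertion for $a\in P$, where $a^\theta=-a$.

Let $a\in P^\perp$. Define $\beta_2,\beta_3$ by cyclic permutation, and put $p_k=\beta_k+\partial_kf_a$. We have $\Lie_{\partial_2}I_3=I_1A=-\Lie_{\partial_3}I_2$. Passing to dual vector fields in \eqref{e-beta} and applying $I_1$, we obtain
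\[
I_1\grad p_1=-A_a\grad f-2A\grad f_a+\sum_{k=1}^3I_k\grad\partial_kf_a .
\]
The right side is invariant under cyclic permutation. Hence $I_1\grad p_1=I_2\grad p_2$, that is, $\grad p_1=-I_3\grad p_2$. This field is Hamiltonian, so it has no divergence. Thus $p_1$ is harmonic, and therefore constant.
\end{proof}

\begin{prop}\label{p-bog}
\begin{enumerate}
\item Over a slice, $4\pi\,\Omega_a(\partial_2,\partial_3)=\partial_1\phi(a^\theta)$, and similarly for cyclic permutations.
\item If $a\in\R\omega_1$, then $\Omega_a(\partial_{k,v},\partial_{k,v'})=0$ for $k=2,3$ and $v,v'\in P^\perp$.
\end{enumerate}
\end{prop}

\begin{proof}
For tangent vectors $\xi,\xi'$ of $B$ we have
\begin{equation}\label{e-push}
\begin{aligned}
\pi_*\Xi(\bF)(\xi,\xi')={}&N\int_M\Xi\big(\bF(\tilde\xi,\tilde\xi'),F^{N-1}\big)\\
&-N(N-1)\int_M\Xi\big(\iota_{\tilde\xi}\bF,\iota_{\tilde\xi'}\bF,F^{N-2}\big).
\end{aligned}
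\end{equation}

(1) At the given point, $\Phi(a^\theta)=\Phi(a)=:\Phi$. By the Bianchi identity and Lemma \ref{l-point}(1), the covariant derivative of $F(a^\theta)$ along $\partial_1$ is $d^\nabla d_1^c\Phi$. After integration by parts, the derivative of $N\int\Xi(\Phi(a^\theta),F(a^\theta)^{N-1})$ along $\partial_1$ is therefore
\begin{equation}\label{e-der}
N\int_M\Xi\big(\nabla_{\partial_1}\Phi(a^\theta),F(a^\theta)^{N-1}\big)-N(N-1)\int_M\Xi\big(\nabla\Phi,d_1^c\Phi,F(a^\theta)^{N-2}\big).
\end{equation}

Choose a unit quaternion $J$ in the span of $I_2,I_3$ whose axis is orthogonal to $a_+$. Then
\[
J^*F(a^\theta)=F(a),\qquad J^*\nabla\Phi=-d_J^c\Phi,\qquad J^*d_1^c\Phi=d^c_{I_1J}\Phi .
\]
The pair $(J,I_1J)$ is a rotation of $(I_2,I_3)$, and $\Xi$ is alternating in two arguments that are one-forms. Applying $J^*$ to the integrands turns \eqref{e-der} into
\[
N\int_M\Xi\big(\nabla_{\partial_1}\Phi(a^\theta),F(a)^{N-1}\big)+N(N-1)\int_M\Xi\big(d_2^c\Phi,d_3^c\Phi,F(a)^{N-2}\big).
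\]
By Lemma \ref{l-point} and \eqref{e-push}, this equals
\[
-\pi_*\Xi(\bF(a))(\partial_2,\partial_3)+c\int_M\frac{\partial\Xi}{\partial x}(F(a)).
\]
For $\Xi=\Xi_0$, the normalizations \eqref{e-norm} and \eqref{e-Theta} give $(n+1)c=0$. The case $\Xi=\Xi_E$ is then the assertion.

(2) Restrict to the K\"ahler classes of $(M,I_k)$. Over them the horizontal distribution is that of a product, and $\Theta(a)$ is the constant form $\alpha(a)$ plus a pullback from the base. Let $c$ be the value of this pullback on $\partial_{k,v},\partial_{k,v'}$.

Since $\Xi$ is odd in $x$, the part of the first integrand in \eqref{e-push} that involves $\bR(\tilde\xi,\tilde\xi')$ contains an odd number of factors $\alpha(a)$. It changes sign under $I_k^*$, so its integral is zero. Applying $I_k^*$ to the second integrand and integrating by parts gives, up to sign,
\[
\int_M\Xi\big(\Phi_v,[R,\Phi_{v'}],F(-a)^{N-2}\big).
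\]
This vanishes for the same reason, because $f_{v,a}=f_{v',a}=0$. So \eqref{e-push} equals $c\int\partial\Xi/\partial x$, and $c=0$ as before.
\end{proof}

\subsection{The differential equation on a slice and its singularities}

Fix a slice $\HH$. Write $a=a_W+a_\perp$ according to $V=W\oplus W^\perp$, and put $\kappa=q(a)$. Define
\[
t_a(e)=-(a,e),\qquad \varphi(e,t)=\psi_\kappa(P_e,e;te+a_\perp).
\]
Then $\phi(a)=\varphi(e,t_a(e))$. On $\HH$ we have
\[
\grad t_a=-a_+,\qquad |dt_a|^2=t_a^2+q(a_W),\qquad \Delta t_a=3t_a .
\]
At a given point, $a^\theta$ has the same $\kappa$, $a_\perp$ and $t_a$ as $a$, and the opposite $dt_a$. So Proposition \ref{p-bog}(1) says that
\begin{equation}\label{e-bog}
4\pi\,\Omega_a=*\big(d_e\varphi-\varphi_t\,dt_a\big)\big|_{t=t_a},
\end{equation}
where $d_e$ is the differential for fixed $t$. In particular, $\Omega_a$ is defined on all of $\HH\cap\G^\circ$ and is a polynomial in $a$.

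For $a_\perp=0$ the polynomial $\varphi$ is odd in $t$, and we expand
\begin{equation}\label{e-exp}
\psi_\kappa(P_e,e;te)=\sum_{j=1,3,\dots,N}\varphi_j(e)\,U_j(t).
\end{equation}

\begin{lem}\label{l-pde}
On $\HH\cap\G^\circ$ we have $\Delta\varphi_j=j(j+2)\varphi_j$.
\end{lem}

\begin{proof}
Take $a\in W$ with $q(a)=\kappa$, and apply $d$ to \eqref{e-bog}. The two mixed terms $\pm\langle d_e\varphi_t,dt_a\rangle$ cancel. Since $\Omega_a$ is closed,
\[
\Delta_e\varphi=(t^2+\kappa)\varphi_{tt}+3t\varphi_t
\]
at $t=t_a(e)$. As $a$ varies, $t_a(e)$ takes infinitely many values, so this holds for all $t$. The $U_j$ are rescaled Chebyshev polynomials of the second kind, and they satisfy $(t^2+\kappa)U_j''+3tU_j'=j(j+2)U_j$.
\end{proof}

The function $G_j$ of the distance to a point is a radial solution of the same equation, with $G_j(\rho)\sim1/\rho$ as $\rho\to0$.

The wall of $\delta$ meets $\HH$ if and only if $q(\delta_W)<0$. It then meets $\HH$ in the single point proportional to $\delta_W$. So the singularities of $\varphi$ are isolated. To determine them we need the following lemma.

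\begin{lem}\label{l-mero}
Let $\X_\pm\to D$ be the families induced by two holomorphic maps from a disc to $\mathfrak M$ that agree on $D\setminus\{0\}$. Suppose that $a\in\Lambda$ has type $(1,1)$ on all fibres. Then the identification of $\hl_-$ with $\hl_+$ over $D\setminus\{0\}$ is meromorphic at $0$. Its order is a rational number whose denominator is bounded in terms of $n$.
\end{lem}

\begin{proof}
The families are bimeromorphic over $D$, by the argument of \cite[\S4]{H2}. Indeed, the volumes of the graphs of $X_{-,z}=X_{+,z}$ are cohomological, hence bounded as $z\to0$. By Bishop's theorem the graphs accumulate at a cycle in the central fibre. The fibres have no vector fields, so the graphs form an open and closed part of the relative cycle space over $D\setminus\{0\}$. The limit therefore lies on a germ of a curve in the cycle space whose other points are the graphs. The union of the cycles on this curve is the graph of a bimeromorphic map.

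Let $p_\pm:\mathscr Y\to\X_\pm$ be a common resolution which is an isomorphism over $D\setminus\{0\}$. Let $L_\pm$ be line bundles on $\X_\pm$ of class $a$. The direct image of $p_+^*L_+\otimes p_-^*L_-^{-1}$ on $D$ is invertible. A generator of it gives a morphism $p_-^*L_-\to p_+^*L_+$ which is an isomorphism over $D\setminus\{0\}$. The differentials of $p_\pm$ identify the relative tangent bundles meromorphically.

Let $\mathcal E_\pm$ be one of the bundles $E\otimes L_\pm$ and $L_\pm^k$. After multiplication by a power of $z$, the identification extends to a morphism $p_-^*\mathcal E_-\to p_+^*\mathcal E_+$. Since $Rp_{\pm*}p_\pm^*\mathcal E_\pm=\mathcal E_\pm$, we obtain a morphism between the derived direct images on $D$. It is a quasi-isomorphism away from $0$, so its determinant is meromorphic. The bound on the denominator is clear from the definition of $\hl$.
\end{proof}

\begin{prop}\label{p-sing}
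Let $e_0\in\HH$ lie on a wall. Let $\rho$ be the distance to $e_0$, and let $\mathbb S$ be a small sphere around $e_0$.
\begin{enumerate}
\item For each $\kappa$ there are constants $c_j$ such that $\varphi_j+c_jG_j(\rho)$ extends smoothly over $e_0$. For $a\in W$ with $q(a)=\kappa$,
\[
\sum_jc_j\,U_j(t_a(e_0))=\int_{\mathbb S}\Omega_a .
\]
\item If $a\in\Lambda$ and $a_+\neq0$ at $e_0$, then $\int_{\mathbb S}\Omega_a$ is the order in Lemma \ref{l-mero} for the two families constructed in Step 2 below.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: coordinates.} Let $a\in V$ satisfy $a_+\neq0$ at $e_0$. Near $e_0$, choose a sign and put $\omega_1=\pm a_+/|a_+|$. The integral curves of $\omega_1$ are the geodesics cut out by the planes $\langle e,a_W\rangle$. They are orthogonal to the level surfaces of $t_a$. The period $\sigma=\omega_2+i\omega_3$ is constant up to a phase along each of them. It lies on the complex curve
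\[
\{[\sigma]\in\PP(W_\C);\ q(\sigma)=(\sigma,a)=0\}.
\]
When $e$ moves with velocity $\xi_2\omega_2+\xi_3\omega_3$, differentiating $(\sigma,e)=(\sigma,a)=0$ gives
\[
\dot\sigma\equiv(\xi_2+i\xi_3)\Big(e+\frac{t_a}{(a,\omega_1)}\,\omega_1\Big)\pmod\sigma .
\]
So the period map is conformal on the level surfaces.

Let $\sigma_0$ be the value of $\sigma$ at $e_0$, and put $z=(\sigma,e_0)/(\sigma,\bar\sigma_0)$. Let $s$ be the arc length along $\omega_1$, measured from the level surface through $e_0$. Then $(z,s)$ are coordinates centred at $e_0$, and the metric is $ds^2$ plus a positive multiple of $|dz|^2$. In particular, $z^m$ is harmonic for every $m\geq0$, and its gradient is orthogonal to that of $t_a$. By \eqref{e-bog}, the form
\[
\Upsilon_{a,m}=4\pi z^m\,\Omega_a-\phi(a)*d(z^m)
\]
is therefore closed away from $e_0$.

\emph{Step 2: integral classes.} Let $a\in\Lambda$, and fix a small $\epsilon>0$. The periods $\sigma(z)$ and the K\"ahler classes $\omega_1(z,\pm\epsilon)$ define two holomorphic maps from a disc to $\mathfrak M$. For $z\neq0$ the segment $|s|\leq\epsilon$ meets no wall, so the two maps agree there by (T1). Let $w$ be the order given by Lemma \ref{l-mero}. Along each segment, $\omega_1$ moves with velocity $e$. By Lemma \ref{l-var}(2) and (Q2),
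\[
u(z):=\int_{-\epsilon}^{\epsilon}\phi(a)\,ds=w\log|z|^2+(\text{a smooth function}).
\]

We integrate $\Upsilon_{a,m}$ over the boundary of the cylinder $|z|\leq r$, $|s|\leq\epsilon$. The contributions of the two ends tend to $0$ with $r$. By \eqref{e-bog}, the side contributes
\[
\int_{|z|=r}\Big(z^m\,r\frac{\partial u}{\partial r}-u\,r\frac{\partial z^m}{\partial r}\Big)\,d\arg z .
\]
As $r\to0$, this tends to $4\pi w$ for $m=0$, and to $0$ for $m\geq1$. This proves (2), and shows that
\begin{equation}\label{e-flux}
\int_{\mathbb S}\Upsilon_{a,m}=0\qquad(m\geq1).
\end{equation}
Positive multiples of $a$ give the same coordinates, and the integral is a polynomial in the multiplier. So \eqref{e-flux} holds for rational $a$. By continuity it holds for all $a\in V$ with $a_+\neq0$.

\emph{Step 3: the pole is simple.} Now let $a\in W$ and $q(a)=\kappa$, so that $\varphi$ is the function \eqref{e-exp}. Condition \eqref{e-flux} reads
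\begin{equation}\label{e-flux2}
\int_{\mathbb S}\Big(z^m\big(\partial_\rho\varphi-\varphi_t\,\partial_\rho t_a\big)-\varphi\,\partial_\rho z^m\Big)\Big|_{t=t_a}=0 .
\end{equation}
The rotations of $\HH$ about $e_0$ permute these conditions as $a$ varies. So \eqref{e-flux2} also holds for the component $\varphi^{(m)}$ of $\varphi$ of degree $m$ in spherical harmonics.

By Lemma \ref{l-pde}, the radial parts of $\varphi_j^{(m)}$ satisfy an ordinary differential equation with a regular singular point at $\rho=0$ and exponents $m$ and $-m-1$. Hence
\[
\varphi^{(m)}=\rho^{-m-1}\big(\mathcal Y(\nu,t)+o(1)\big),
\]
and this expansion can be differentiated. Here $\mathcal Y$ is a spherical harmonic of degree $m$ in the direction $\nu$, and a polynomial in $t$. Shrinking $\mathbb S$ in \eqref{e-flux2} gives
\[
(2m+1)\int_{S^2}\mathcal Y(\nu,t_a(e_0))\,(\nu_2+i\nu_3)^m\,d\nu=0,
\]
where the first coordinate axis is that of $a_+$. For every large value of $t_a(e_0)$, all axes occur. The functions $(\nu_2+i\nu_3)^m$ for all axes span the spherical harmonics of degree $m$. So $\mathcal Y=0$, and $\varphi_j^{(m)}$ is regular for all $m\geq1$.

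Solve the Dirichlet problem for $\Delta-j(j+2)$ on a small ball, with the boundary values of $\varphi_j-\varphi_j^{(0)}$. The solution has the same components as $\varphi_j-\varphi_j^{(0)}$, so the latter function is smooth. The radial function $\varphi_j^{(0)}$ is a multiple of $G_j(\rho)$ plus a smooth function. This proves the first part of (1). The second part follows from \eqref{e-bog} by shrinking $\mathbb S$.
\end{proof}

\begin{prop}\label{p-wall}
For $\delta\in\D$ there is a polynomial $w_\delta(y,\kappa)$, odd and of degree at most $N$ in $y$, with the following properties.
\begin{enumerate}
\item It depends only on the $\Gamma$-orbit of $\delta$.
\item In Proposition \ref{p-sing}, for all $a\in V$,
\[
\int_{\mathbb S}\Omega_a=\sum_{\delta\in\D,\ \delta\perp P_{e_0},\ (\delta,e_0)>0}w_\delta((\delta,a),q(a)).
\]
\item It computes the order of $\hl_-\to\hl_+$ as described in the introduction.
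\end{enumerate}
\end{prop}

\begin{proof}
Consider the pairs $(P,e_0)$ in which $P$ lies on the wall of $\delta$ and on no other wall, and $e_0\in P^\perp$ satisfies $q(e_0)=-1$ and $(\delta,e_0)>0$. They form a connected manifold, because the other walls have codimension three in the given one. Each pair determines a slice, and $\int_{\mathbb S}\Omega_a$ depends continuously on the pair.

Let $a\in\Lambda\setminus\R\delta$. Then $a_+\neq0$ on a dense set of pairs. There the integral is rational with bounded denominator, by Proposition \ref{p-sing}(2). Hence it is independent of the pair. As the integral is a polynomial in $a$, the same holds for all $a\in V$.

This polynomial is odd, has degree at most $N$, and is invariant under the stabilizer of $\delta$ in $\Gamma$. By (T2) and Borel's density theorem, it is invariant under $SO(\delta^\perp)$. So it has the form $w_\delta((\delta,a),q(a))$. This proves (1), and it proves (2) when $e_0$ lies on a single wall.

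In general, move $W$ slightly, so that the projections of non-proportional wall classes orthogonal to $P_{e_0}$ become non-proportional. The singular point splits into points that lie on one wall each. Stokes' theorem and continuity give (2).

For (3), the two Kuranishi families agree over the complement of the divisor $\delta^\perp$ in a small neighbourhood of the period in $a^\perp$, by (T1). The order in question is a winding number around this divisor, so it does not depend on the transversal disc. Choose $\omega_1$ to be a general point of the common face of the K\"ahler cones, and take $e_0=-\delta/|\delta|$. Then Step 2 above provides such a disc.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{ss-proof}

Put $W=P\oplus\R e$, and let $\HH$ be the slice through $e$. A wall class $\delta$ lies in $\D(P,e)$ exactly when $q(\delta_W)<0$ and $e_\delta:=-\delta_W/|\delta_W|$ lies in $\HH$. In that case $\mu_\delta=|\delta_W|$, and $\rho_\delta$ is the distance from $e$ to $e_\delta$. Thus $\D(P,e)$, $\mu_\delta$ and $c_{\delta,j}$ are constant along $\HH$.

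\begin{lem}\label{l-conv}
The series \eqref{e-series} converges absolutely, and its tails tend to zero uniformly on compact sets of pairs $(P,e)$ with $P\in\G$. Its sum is continuous where $P\in\G^\circ$.
\end{lem}

\begin{proof}
All constants below are uniform on compact sets. We use the Euclidean norm $\|x\|^2=|x_+|^2+|x_-|^2$. By (T2), $q(\delta)=-\mu_\delta^2-\|\delta_\perp\|^2$ is bounded, and finitely many polynomials $w_\delta$ occur. So $\mu_\delta$ and $\delta_\perp$ are bounded. Moreover $c_{\delta,j}=\mu_\delta^j\,\tilde c_{\delta,j}$, where $\tilde c_{\delta,j}$ is a polynomial in $\mu_\delta^2$ and is bounded. We have
\[
c_{\delta,j}\,G_j(\rho_\delta)=\tilde c_{\delta,j}\,\frac{\big((\delta,e)-|\delta_+|\big)^{j+1}}{|\delta_+|},\qquad
(\delta,e)-|\delta_+|=\frac{\mu_\delta^2}{(\delta,e)+|\delta_+|}.
\]
Each term, extended by zero for $\delta\notin\D(P,e)$, is therefore continuous off the walls. Since $j\geq1$, it is $O((\delta,e)^{-3})$ for large $(\delta,e)$. It suffices to prove that
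\begin{equation}\label{e-count}
\#\{\delta\in\D(P,e);\ (\delta,e)\leq T\}=O(T^{8/3})\qquad(T\to\infty).
\end{equation}

The classes in \eqref{e-count} lie within bounded distance of the three-dimensional cone
\[
\mathcal C=\{r(\nu-e);\ \nu\in P,\ |\nu|=1,\ 0\leq r\leq T\}.
\]
Put $T_0=T^{1/9}$. Call such a class $\delta$ \emph{crowded} if there is another one, $\delta+\eta$, with $1\leq\|\eta_W\|\leq T_0$.

Any two uncrowded classes in a ball of diameter $T_0$ are at bounded distance. So such a ball contains $O(1)$ of them, and there are $O(T^3/T_0^3)=O(T^{8/3})$ uncrowded classes.

There are $O(T_0^4)$ possible vectors $\eta$, since $\eta_\perp$ is bounded. Fix one. For a class $\delta$ crowded by $\eta$ we have
\[
2(\delta,\eta)=q(\delta+\eta)-q(\delta)-q(\eta)=O(T_0^2).
\]
So the unit ball around $\delta$ lies over the part of $\mathcal C$ where $r\,|(\nu,\eta)-(e,\eta)|=O(T_0^2)$. For fixed $r$, this condition defines a set of area $O(T_0^2/r)$ on the sphere of directions $\nu$. If $|\eta_+|\geq1/4$, this is the formula for the area of a spherical zone. Otherwise $|(e,\eta)|\geq3/4$, and the set is empty unless $r=O(T_0^2)$. Comparing volumes, we find $O(T_0^2T^2)$ classes for each $\eta$. Hence there are $O(T_0^6T^2)=O(T^{8/3})$ crowded classes.
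\end{proof}

\begin{proof}[Proof of Theorem \ref{t-main}]
Suppose first that $W$ is defined over $\Q$ and contains no non-zero rational isotropic vector. By (T2), the elements of $\Gamma$ that fix $W^\perp$ pointwise and preserve $\HH$ form an arithmetic subgroup of $O(W)$. It acts cocompactly on $\HH$. For $j=1,3,\dots,N$, consider the invariant function
\[
\varphi_j+\sum_{\delta\in\D(P,e)}c_{\delta,j}\,G_j(\rho_\delta)
\]
on $\HH\cap\G^\circ$. By Lemmas \ref{l-pde} and \ref{l-conv}, it is an eigenfunction of $\Delta$ with eigenvalue $j(j+2)>0$. For $a\in W$ we have $(\delta,a)=\mu_\delta\,t_a(e_\delta)$. So Propositions \ref{p-sing} and \ref{p-wall} show that its singularities cancel. A smooth eigenfunction with positive eigenvalue has no positive maximum and no negative minimum. By cocompactness the function vanishes. This proves the theorem for such $W$.

These subspaces are dense among all subspaces of signature $(3,1)$. Indeed, by Meyer's theorem an indefinite rational quadratic form of rank at least four represents every non-zero rational number. Since $b_2\geq7$, we can choose successively orthogonal vectors in $\Lambda_\Q$ with squares $-7,1,1,1$. They span an anisotropic subspace. Its orbit under $SO(\Lambda_\Q)$ is dense, because this group is dense in $SO(V)$.

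Both sides of the asserted identity are continuous in $(P,e)$, by Lemma \ref{l-conv}. So the identity holds in general.
\end{proof}

Theorem \ref{t-1} follows from Theorem \ref{t-main}, Lemma \ref{l-var}(2) and Lemma \ref{l-Psi}.

\subsection{Proof of Theorem \ref{t-2}}

At $s=0$ the torsion equals $1$ \cite{GK}. We recall the reason. The curvature of $E\otimes L$ is invariant under the quaternions. In the Lichnerowicz formula it therefore acts on $(0,p)$-forms through $\mathfrak{sp}$. So the Laplacian commutes with the wedge product by the conjugate symplectic form, and $\zeta_p=\zeta_{2n-p}$. Hence $\sum(-1)^pp\,\zeta_p=n\sum(-1)^p\zeta_p=0$.

The classes $\omega_r$ between $\omega_0$ and $\omega_s$ are K\"ahler, and $\dot\omega_r=e_r$. Let $P_r$ be the three-plane of $\omega_r$. At $P_r$ we have $a_-=|a|\cosh r\ e_r$. By Theorem \ref{t-1},
\[
\log\tau(E\otimes L,\omega_s)=-\int_0^s\mathcal S_\kappa(P_r,e_r;|a|\cosh r)\,dr .
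\]
Since $\kappa=-|a|^2$, we have $U_j(|a|\cosh r)=|a|^j\sinh((j+1)r)/\sinh r$. All pairs $(P_r,e_r)$ belong to one slice. By Lemma \ref{l-conv} we may integrate term by term. \qed

\subsection{Proof of Theorem \ref{t-3}}

Restrict the Kuranishi family to a holomorphic disc with the given tangent line. This disc embeds in $\G^\circ$, with $\omega_1=a/|a|$ constant. Let $\mathcal J$ be the complex structure of the total space.

The horizontal distribution is invariant under $\mathcal J$. To see this, let $\sigma$ be a holomorphic relative symplectic form. If $\tilde\xi$ is horizontal, then $\Lie_{\mathcal J\tilde\xi}\sigma=i\Lie_{\tilde\xi}\sigma$ is harmonic. So the difference between $\mathcal J\tilde\xi$ and the horizontal lift of its projection preserves $\sigma$, and vanishes.

Since $f_{v,a}=0$, the form $\Theta(a)$ has no mixed components. It is thus a closed $(1,1)$-form for which the horizontal lifts are orthogonal to the fibres. Give $L$ a metric with fibrewise harmonic curvature. The difference $\Theta(a)-c_1(L,h)$ is a closed $(1,1)$-form that vanishes on the fibres. Its contraction with a lift of type $(1,0)$ is a closed $(0,1)$-form on each fibre, hence zero. So the difference is a pullback. After multiplying $h$ by a function on the disc, we have $\Theta(a)=c_1(L,h)$.

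By (Q3), $\nabla$ is the Chern connection of the relative tangent bundle. Put $\gamma=c_1(\pi_*\Omega^2_\pi,h_{L^2})$. The form $\bR'$ is a multiple of $I_1$. The relative canonical bundle is isometric, up to a constant, to the pullback of $(\pi_*\Omega_\pi^2)^n$. Taking traces gives $\frac{i}{2\pi}\bR'=-\frac12\gamma\cdot\mathrm{id}$.

The eigenvalues of an element of $\mathfrak{sp}(n)$ come in opposite pairs, and $\log\Td(x)-x/2$ is even. So adding a scalar $\epsilon$ to the argument multiplies $\Td\cdot\ch_E$ by $1+(n+d)\epsilon+O(\epsilon^2)$. By (Q3),
\[
c_1(\lambda(E\otimes L),\|\cdot\|_Q)=\Omega_a-\frac{n+d}{2}\,\chi(E\otimes L)\,\gamma .
\]
The same computation shows that $\ell(L)$ is flat, by \eqref{e-Theta} and because $\chi(L^k)$ is even in $k$.

The given tangent line is spanned by
\[
\xi=\partial_{2,v'}+\partial_{3,v''},\qquad \xi'=\partial_{3,v'}-\partial_{2,v''}.
\]
Let $H$ be the Hessian of $\Psi_\kappa(P;\cdot)$ at $0$, viewed as a quadratic form. At the given point, $t_a=0$ and $\partial_1t_a=-|a|$ on every slice, and $\varphi$ is odd in $t$. Hence \eqref{e-bog} gives $4\pi\,\Omega_a(\partial_{2,v},\partial_{3,v})=|a|H(v)$. By Proposition \ref{p-bog}(2),
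\[
\Omega_a(\xi,\xi')=\frac{|a|}{4\pi}\big(H(v')+H(v'')\big).
\]
By \eqref{e-hh}, $\bR'$ vanishes on the pairs $\partial_{k,v'},\partial_{k,v''}$. So Lemma \ref{l-point}(2) gives $\gamma(\xi,\xi')=(|v'|^2+|v''|^2)/2\pi$. Finally, the series for $H$ follows from Theorem \ref{t-main}, since $U_j'(0)=(j+1)\kappa^{(j-1)/2}$ for odd $j$. \qed

\section{Some examples}\label{s-3}

\subsection{The BCOV combination twisted by a line bundle}

Consider the line
\[
\bigotimes_p\hl(\Omega^p_X,L)^{(-1)^pp}.
\]
In degrees at most $N$ one has \cite{BCOV}
\[
\Td\cdot\sum_p(-1)^pp\ch(\Omega^p)=-c_{2n-1}+nc_{2n}-\tfrac1{12}c_1c_{2n}.
\]
Odd Chern polynomials vanish on $\mathfrak{sp}(n)$. So the polynomial $\Xi$ of this combination is $nxc_{2n}$, and $\phi$ is linear in $a$. It follows that $w_\delta(y,\kappa)=m_\delta y$ with $m_\delta\in\Q$. Only $j=1$ occurs, and Theorem \ref{t-1} gives
\[
\Psi(P;v)=-\frac12\sum_{\delta\in\D}m_\delta\,\frac{\max\big\{(\delta,v)-|v|\,|\delta_+|,\ 0\big\}^2}{|\delta_+|}.
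\]
In particular, the right side is a quadratic form in $v\in P^\perp$. Its polarization gives the variation of the twisted BCOV metric with the K\"ahler class, for all line bundles at once.

\subsection{Line bundles on manifolds of $K3^{[2]}$-type}\label{ss-k32}

Let $E=\mathcal O$. Let $S$ be a K3 surface whose Picard group is generated by a line bundle $L_0$ with $L_0^2=-4$. Then $S$ contains no curves and $\chi(L_0)=0$, so $L_0$ is acyclic. The induced line bundle on $S^{[n]}$ has cohomology $\Sym^nH^*(S,L_0)=0$, and its class is orthogonal to some K\"ahler class. So Theorem \ref{t-2} applies to this pair and to its small deformations, for every $n$.

For $K3^{[2]}$-type, the wall classes are the $\delta$ with $q(\delta)=-2$, and those with $q(\delta)=-10$ and $(\delta,\Lambda)=2\Z$ \cite{HT}, \cite{Mo}. Write $(\delta,\Lambda)=m\Z$. The Euler characteristic of $L$ is $\chi=(\kappa+4)(\kappa+6)/8$.

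\begin{prop}\label{p-k32}
For manifolds of $K3^{[2]}$-type and $E=\mathcal O$, put $k=y/m$. Then
\[
w_\delta(y,\kappa)=
\begin{cases}
\displaystyle -\binom{k+2}{5}+\frac{k\chi}{90} & \text{if } q(\delta)=-10,\ m=2,\\[3mm]
\displaystyle \frac1{10}\binom{k+1}{3}(k^2+5\kappa+26)+\frac{13k\chi}{90} & \text{if } q(\delta)=-2,\ m=1,\\[3mm]
\displaystyle \frac25\binom{k+1}{3}(4k^2+5\kappa+29)+\frac{58k\chi}{90} & \text{if } q(\delta)=-2,\ m=2.
\end{cases}
\]
\end{prop}

\begin{proof}
Since $w_\delta$ is a polynomial, we may assume that $X_+$ is projective of Picard rank two and that $k$ is large. The face $\delta^\perp$ contracts a $\PP^r$-bundle $Z\to S$ of codimension $r$, whose lines have class $\delta/m$. In the first case $r=2$ and $S$ is a point. In the other two cases $r=1$, $S$ is a K3 surface and $[Z]=m\delta$. See \cite{HT}, \cite{vGK}.

Write $Z=\PP(\mathcal A)$ for a possibly twisted bundle $\mathcal A$ with trivial determinant. Write $L|_Z=\mathcal O(k)\otimes\mathcal B$, where $\mathcal B$ is a twisted line bundle on $S$. The family $\X_-$ is the standard flop of $\X_+$ along $Z$ \cite[\S3]{H1}; the argument there is local on $S$. The common blowup has exceptional divisor $Q=\PP(\mathcal A)\times_S\PP(\mathcal A^*)$, with normal bundle $\mathcal O(-1,-1)$. On this blowup, $L_-=L_+(kQ)$. The order of $\lambda(L_-)\to\lambda(L_+)$ is therefore
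\begin{align*}
w^0&=-\sum_{l=1}^k\chi\big(Q,\mathcal O(k-l,-l)\otimes\mathcal B\big)\\
&=(-1)^{r+1}\chi\big(S,\Sym^{k-r-1}(\mathcal A^*\oplus\mathcal A^*)\otimes\mathcal B\big).
\end{align*}
For $r=2$ this is $-\binom{k+2}5$. For $r=1$, the Riemann--Roch theorem gives
\[
w^0=\binom{k+1}3\Big(2+\frac{c_1(\mathcal B)^2}2\Big)-2c_2(\mathcal A)\binom{k+2}5 .
\]

For $r=1$ the normal bundle of $Z$ in $X_+$ is $\mathcal O(-2)$. Let $a_0$ be the projection of $a$ to $\delta^\perp$, so that $q(a_0)=\kappa+y^2/2$. The Fujiki relation $\int x^4=3q(x)^2$ yields
\[
8c_2(\mathcal A)=[Z]^4=12m^4,\qquad -2c_1(\mathcal B)^2=[Z]^2a_0^2=-2m^2q(a_0).
\]
Substituting these values, we find that $w^0$ is the first summand in each of the three cases.

The order for $\ell(L)$ is the part of $w^0$ that is linear in $a$. This part is $-k/30$, $-13k/30$ and $-58k/30$ respectively. Subtracting $\chi/3$ times it from $w^0$ gives $w_\delta$.
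\end{proof}

With Proposition \ref{p-k32}, the right sides of Theorems \ref{t-1}, \ref{t-2} and \ref{t-3} for line bundles on manifolds of $K3^{[2]}$-type involve only the lattice, the periods and $c_1(L)$.

\begin{thebibliography}{99}

\bibitem{AV1} E. Amerik and M. Verbitsky, \emph{Rational curves on hyperk\"ahler manifolds}, Int. Math. Res. Not. (2015), 13009--13045.

\bibitem{AV2} E. Amerik and M. Verbitsky, \emph{Teichm\"uller space for hyperk\"ahler and symplectic structures}, J. Geom. Phys. \textbf{97} (2015), 44--50.

\bibitem{AV3} E. Amerik and M. Verbitsky, \emph{Morrison--Kawamata cone conjecture for hyperk\"ahler manifolds}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{50} (2017), 973--993.

\bibitem{At} M. F. Atiyah, \emph{Magnetic monopoles in hyperbolic spaces}, Vector bundles on algebraic varieties (Bombay, 1984), Oxford Univ. Press, 1987, 1--33.

\bibitem{BL} B. Bakker and C. Lehn, \emph{The global moduli theory of symplectic varieties}, J. Reine Angew. Math. \textbf{790} (2022), 223--265.

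\bibitem{BCOV} M. Bershadsky, S. Cecotti, H. Ooguri and C. Vafa, \emph{Kodaira--Spencer theory of gravity and exact results for quantum string amplitudes}, Comm. Math. Phys. \textbf{165} (1994), 311--427.

\bibitem{BGS} J.-M. Bismut, H. Gillet and C. Soul\'e, \emph{Analytic torsion and holomorphic determinant bundles I, II, III}, Comm. Math. Phys. \textbf{115} (1988), 49--78, 79--126, 301--351.

\bibitem{EFM} D. Eriksson, G. Freixas i Montplet and C. Mourougane, \emph{BCOV invariants of Calabi--Yau manifolds and degenerations of Hodge structures}, Duke Math. J. \textbf{170} (2021), 379--454.

\bibitem{FLY} H. Fang, Z. Lu and K.-I. Yoshikawa, \emph{Analytic torsion for Calabi--Yau threefolds}, J. Differential Geom. \textbf{80} (2008), 175--259.

\bibitem{vGK} B. van Geemen and G. Kapustka, \emph{Contractions of hyper-K\"ahler fourfolds and the Brauer group}, arXiv:2105.07697.

\bibitem{GK} A. Gerasimov and A. Kotov, \emph{Transgression on hyperk\"ahler manifolds and generalized higher torsion forms}, arXiv:math/0012248.

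\bibitem{HT} B. Hassett and Y. Tschinkel, \emph{Moving and ample cones of holomorphic symplectic fourfolds}, Geom. Funct. Anal. \textbf{19} (2009), 1065--1080.

\bibitem{H1} D. Huybrechts, \emph{Birational symplectic manifolds and their deformations}, J. Differential Geom. \textbf{45} (1997), 488--513.

\bibitem{H2} D. Huybrechts, \emph{Compact hyperk\"ahler manifolds: basic results}, Invent. Math. \textbf{135} (1999), 63--113.

\bibitem{I1} D. Imaike, \emph{Analytic torsion for irreducible holomorphic symplectic fourfolds with involution, I: construction of an invariant}, arXiv:2406.18023.

\bibitem{I3} D. Imaike, \emph{Analytic torsion for irreducible holomorphic symplectic fourfolds with involution, III: relation with the BCOV invariant}, arXiv:2412.00041.

\bibitem{KOP} E. Kiritsis, N. A. Obers and B. Pioline, \emph{Heterotic/type II triality and instantons on K3}, J. High Energy Phys. (2000), no.~1, 029.

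\bibitem{LY} N. C. Leung and S. Yi, \emph{Analytic torsion for quaternionic manifolds and related topics}, arXiv:dg-ga/9710022.

\bibitem{LSWY} Y.-H. Lin, S.-H. Shao, Y. Wang and X. Yin, \emph{Supersymmetry constraints and string theory on K3}, arXiv:1508.07305.

\bibitem{Ma1} E. Markman, \emph{A survey of Torelli and monodromy results for holomorphic-symplectic varieties}, Complex and differential geometry, Springer Proc. Math. \textbf{8}, 2011, 257--322.

\bibitem{Ma2} E. Markman, \emph{On the existence of universal families of marked irreducible holomorphic symplectic manifolds}, Kyoto J. Math. \textbf{61} (2021), 207--223.

\bibitem{Mo} G. Mongardi, \emph{A note on the K\"ahler and Mori cones of hyperk\"ahler manifolds}, Asian J. Math. \textbf{19} (2015), 583--591.

\bibitem{RS} D. B. Ray and I. M. Singer, \emph{Analytic torsion for complex manifolds}, Ann. of Math. \textbf{98} (1973), 154--177.

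\bibitem{V} M. Verbitsky, \emph{Mapping class group and a global Torelli theorem for hyperk\"ahler manifolds}, Duke Math. J. \textbf{162} (2013), 2929--2986; errata, ibid. \textbf{169} (2020), 1037--1038.

\bibitem{Y} K.-I. Yoshikawa, \emph{K3 surfaces with involution, equivariant analytic torsion, and automorphic forms on the moduli space}, Invent. Math. \textbf{156} (2004), 53--117.

\bibitem{Za} D. Zagier, \emph{From quadratic functions to modular functions}, Number theory in progress, Vol.~2, de Gruyter, 1999, 1147--1178.

\end{thebibliography}

\end{document}
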